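\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\levi}{\mathcal{L}}
\newcommand{\K}{\kappa_\sigma}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{GAGA and pseudoconcavity on open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a normal quasi-projective complex variety. We show that all meromorphic functions, holomorphic sections and analytic hypersurfaces of $U$ are algebraic if and only if algebraic line bundles on $U$ have finite dimensional spaces of sections. For the complement of a divisor in a projective manifold, this happens exactly when the divisor has numerical dimension zero, and exactly when the complement is pseudoconcave. We also answer an analytic form of a question of Koll\'ar: on any connected complex manifold, finite dimensionality of the sections of all line bundles implies polynomial growth and Siegel's theorem on meromorphic functions.
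\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

On a projective variety, the sections of a line bundle form a finite dimensional space, these dimensions grow polynomially under taking powers, and over $\cc$ all holomorphic sections are algebraic. In connection with Zariski's form of Hilbert's 14th problem, Koll\'ar asked whether the first property implies the second on an open variety. This was answered affirmatively by Di Cerbo \cite{DC}. We prove that the first property is in fact equivalent to the third. The result determines the open varieties on which Chow's theorem for hypersurfaces and Serre's GAGA for sections hold.

\begin{theorem}\label{gaga}
Let $U$ be a normal quasi-projective complex variety of dimension $n\geq 2$. The following are equivalent:
\begin{enumerate}
\item[i)] $H^0(U,L)$ is finite dimensional for every algebraic line bundle $L$.
\item[ii)] $H^0(U,V)=H^0(U^{\an},V^{\an})$ for every algebraic vector bundle $V$.
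\item[iii)] Every meromorphic function on $U^{\an}$ is rational.
\item[iv)] Every closed analytic hypersurface of $U^{\an}$ is algebraic.
\item[v)] Every holomorphic vector bundle on $U^{\an}$ has a finite dimensional space of sections.
\end{enumerate}
\end{theorem}

If $D$ is a big Cartier divisor on a normal compactification, then by Kodaira's lemma i) just says that $h^0(U,mD)<\infty$ for all $m$. This is the condition studied in \cite{DC}. It concerns only sections with poles at infinity, yet it rules out essential singularities. The reason is the following geometric characterization.

\begin{theorem}\label{concave}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$, let $E$ be a reduced divisor and set $U:=X\setminus E$. The following are equivalent:
\begin{enumerate}
\item[i)] $H^0(U,L)$ is finite dimensional for every algebraic line bundle $L$.
\item[ii)] $\K(E)=0$.
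\item[iii)] $U$ has a smooth projective compactification with simple normal crossing boundary $\sum E_j$, carrying a divisor $F=\sum a_jE_j$ with all $a_j>0$, such that none of the restrictions $F|_{E_j}$ is pseudo-effective.
\item[iv)] $U^{\an}$ has a smooth exhaustion function whose Levi form has at least two negative eigenvalues outside a compact set.
\end{enumerate}
\end{theorem}

On a surface, iii) says that the boundary is negative definite, and iv) then comes from Grauert's contraction theorem \cite{Gra}. Theorem \ref{concave} extends this criterion to all dimensions, without contracting the boundary.

Our last main result deals with Koll\'ar's question in the analytic category. Siegel \cite{Sie} obtained its conclusions for compact manifolds, and Andreotti \cite{And} for pseudoconcave ones. We assume only finite dimensionality.

\begin{theorem}\label{siegel}
Let $M$ be a connected complex manifold of dimension $n$ on which every holomorphic line bundle has a finite dimensional space of sections. Then the field of meromorphic functions on $M$ is finitely generated over $\cc$, of transcendence degree $k\leq n$. Moreover, for every holomorphic line bundle $L$ there is a constant $C$ such that $h^0(M,L^m)\leq Cm^k$ for all $m\geq1$.
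\end{theorem}

Comparison theorems for non-complete varieties are discussed in \cite[Chapter VI]{Har}. When the boundary has codimension at least two in some normal compactification, conditions ii)--iv) of Theorem \ref{gaga} are classical, and the concavity of complements of such subsets in manifolds is due to Ohsawa \cite{Ohs}. Once pseudoconcavity is known, algebraicity and extension theorems are available from the work of Andreotti \cite{And} and Dingoyan \cite{Din1,Din2}. See \cite{Fek} for recent results on the opposite case of a nef boundary. In Theorem \ref{concave}, the equivalence of i) and ii) goes back to \cite{Nak}, see also \cite{DC}. The new implications are those leading from i) to iii) and iv).

We obtain iii) by combining the orthogonality estimate of \cite{BDPP} with an intersection inequality on the boundary. To reach iv), we glue the metrics that Yang's theorem \cite{Yan} provides on the individual components. Theorem \ref{siegel} is proved by solving an $L^2$ problem on the domain of existence of a single function, so that no convexity or K\"ahler assumption on $M$ is needed. The choice of weight there is Bombieri's \cite{Bom}, and the idea of playing $L^2$ sections against a finiteness theorem appears in \cite{NR}.

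The last section contains applications, among them a description of the locally Stein domains in projective manifolds that have finite dimensional spaces of sections.

\section{Preliminaries}

We work over $\cc$. A hypersurface is a closed subset of pure codimension one, possibly with infinitely many components in the analytic case.

\subsection*{Volumes} We use the following standard facts. See \cite{Laz}, in particular 9.3.2, 9.4.26, 2.2.15 and 11.4.11.

\begin{theorem}\label{facts}
Let $X$ be a smooth projective variety of dimension $n$, $D$ a divisor, $x$ a point and $r\geq n$ an integer.
\begin{enumerate}
\item[i)] If $\vol(D)>r^n$, there is an effective $\Delta\sim_\qq D$ of multiplicity at least $r$ at $x$. Its multiplier ideal satisfies $\mathcal J(\Delta)\subseteq\mathfrak m_x^{r-n+1}$.
\item[ii)] If $\Delta$ is an effective $\qq$-divisor, $D-\Delta$ is ample and $A$ is very ample, then $\oo_X(K_X+D+nA)\otimes\mathcal J(\Delta)$ is globally generated.
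\item[iii)] If $P$ and $Q$ are nef $\qq$-divisors, then $\vol(P-Q)\geq P^n-nP^{n-1}\cdot Q$.
\item[iv)] If $D$ is big and $M_m$ is the moving part of $|mD|$ on a log resolution of its base ideal, then $\vol(D)=\limsup M_m^n/m^n$.
\end{enumerate}
\end{theorem}

By \cite[V.1.11, V.1.12]{Nak}, an effective divisor $E$ has numerical dimension $\K(E)=0$ if and only if $h^0(X,B+mE)$ is bounded in $m$ for every divisor $B$.

\subsection*{Concavity} We write $\levi\rho$ for the Levi form of a function $\rho$, viewed as a Hermitian form on $(1,0)$-vectors.

\begin{definition}
A connected complex manifold of dimension $n\geq2$ is $(n-1)$-concave if it has a smooth exhaustion function $\rho$ such that $\levi\rho$ has at least two negative eigenvalues outside a compact set.
\end{definition}

\begin{theorem}[\cite{AG}, Th\'eor\`eme 14; \cite{And}]\label{finite}
On an $(n-1)$-concave manifold, every holomorphic vector bundle has a finite dimensional space of sections.
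\end{theorem}

\begin{theorem}[\cite{Yan}]\label{yang}
If a line bundle on a projective manifold is not pseudo-effective, then it has a smooth Hermitian metric whose curvature has a negative eigenvalue at every point.
\end{theorem}

\subsection*{Riemann domains} A Riemann domain is a connected complex manifold $\Omega$ with a local biholomorphism $z:\Omega\to\cc^k$. We denote by $dV$ the pull-back of Lebesgue measure. For $y\in\Omega$, let $\delta(y)$ be the supremum of the radii of the balls centered at $z(y)$ on which $z$ has a local inverse passing through $y$.

We need two classical theorems, see \cite{JP}. First, if $\Omega$ is Stein and $\delta<\infty$, then $-\log\delta$ is plurisubharmonic. Second, every connected component of the \'etal\'e space of $\oo_{\cc^k}$ is Stein. Indeed, it is the domain of existence of its tautological function, so Oka's theorem applies.

\begin{theorem}\label{ot}
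Let $z:\Omega\to\cc^k$ be a Stein Riemann domain, let $\varphi$ be plurisubharmonic and let $y$ be a point with $\varphi(y)>-\infty$. There is a holomorphic function $g$ on $\Omega$ with $g(y)=1$ and
\[
\int_\Omega|g|^2e^{-\varphi}(1+|z|^2)^{-2k}\,dV\leq Ce^{-\varphi(y)},
\]
where $C$ depends only on $k$ and on an upper bound for $|z(y)|$.
\end{theorem}

This is the Ohsawa--Takegoshi theorem \cite{OT} applied $k$ times, to the functions $z_i-z_i(y)$. Each step contributes the weight $(1+|z_i-z_i(y)|^2)^{-2}$.

\section{Negativity of the boundary}

In this section $X$ is a smooth projective variety of dimension $n\geq2$, $E$ is a nonzero reduced divisor, $U=X\setminus E$, and $A$ is very ample. We first turn finite dimensionality into a bound on volumes. A bound of this kind is also the main point of \cite{DC}; we give a direct proof.

\begin{lemma}\label{bounded}
If $h^0(U,K_X+(n+2)A)$ is finite, then
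\[
v:=\sup_{t\in\mathbb N}\vol(A+tE)<\infty.
\]
\end{lemma}

\begin{proof}
Fix $x\in U$. The nonzero elements of $H^0(U,K_X+(n+2)A)$ vanish at $x$ to order at most some integer $b$. Suppose that $\vol(A+tE)>r^n$ with $r\geq n$, and choose $\Delta\sim_\qq A+tE$ as in Theorem \ref{facts} i). Part ii) of that theorem, with $D=2A+tE$, gives a nonzero section of $K_X+(n+2)A+tE$ vanishing to order at least $r-n+1$ at $x$. Restricting to $U$, we get $r\leq b+n-1$.
\end{proof}

The next step is the orthogonality argument of \cite{BDPP}, made uniform in $t$.

\begin{lemma}\label{orthogonal}
Assume $v<\infty$. There is a log resolution $\mu:X'\to X$ of $(X,E)$, an isomorphism over $U$, and an effective $\qq$-divisor $G$ supported on $\mu^{-1}(E)$, such that $H:=\mu^*A+G$ is nef and
\[
H^{n-1}\cdot\mu^*E<1.
\]
\end{lemma}

\begin{proof}
The base ideal of $|m(A+tE)|$ contains $\oo_X(-mtE)$. So it has a log resolution $\mu$ as in the statement, and the fixed part is at most $mt\,\mu^*E$. The moving part divided by $m$ is therefore a nef divisor $H=\mu^*A+G$ of the required form. We have $H^n\leq v$, and by Theorem \ref{facts} iv) we can make $H^n$ arbitrarily close to $v$.

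Fix an integer $c\geq1$ such that $cA\pm E$ are nef, and put $B=\mu^*(cA+E)$. Since $2c\,\mu^*A-B$ is nef and $H-\mu^*A$ is effective,
\[
0\leq H^i\cdot B^j\cdot(\mu^*A)^{n-i-j}\leq(2c)^jH^n\leq(2c)^nv.
\]
For rational $0<s\leq1$, write $H+s\mu^*E=(H+sB)-sc\,\mu^*A$. This divisor is bounded above by $\mu^*(A+t'E)$ for some $t'$. Theorem \ref{facts} iii) gives
\[
v\geq\vol(H+s\mu^*E)\geq H^n+ns\,H^{n-1}\cdot\mu^*E-Cs^2,
\]
where $C$ depends only on $n$, $c$ and $v$. Choose first $s$ with $Cs<n/2$, and then $H$ with $v-H^n<ns/2$.
\end{proof}

We also need a known form of the negativity lemma, whose proof we recall. Let $E_1,\dots,E_p$ be the components of $\mu^{-1}(E)$.

\begin{lemma}\label{negativity}
Let $Z$ be a real divisor on $X'$ such that $Z|_{E_j}$ is pseudo-effective for all $j$. Then $Z\leq\mu^*\mu_*Z$.
\end{lemma}

\begin{proof}
Write $Z-\mu^*\mu_*Z=B^+-B^-$, with $B^\pm$ effective, exceptional and without common components. Suppose $B^+\neq0$ and let $d=\dim\mu(B^+)\leq n-2$. Take $A'$ very ample on $X'$. Let $S$ be the smooth irreducible surface cut out by $d$ general members of $|\mu^*A|$ and $n-2-d$ general members of $|A'|$.

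The divisor $B^+|_S$ is nonzero, effective and contracted by the generically finite map $\mu|_S$. The Hodge index theorem gives $(B^+|_S)^2<0$. Since $\mu^*\mu_*Z\cdot B^+\cdot S=0$ and $B^-\cdot B^+\cdot S\geq0$, we find $Z\cdot B^+\cdot S<0$. This is impossible, because $Z$ is pseudo-effective on every component of $B^+$.
\end{proof}

\begin{proposition}\label{negative}
On the variety $X'$ of Lemma \ref{orthogonal} there is a divisor $F=\sum a_jE_j$, with positive integer coefficients, such that no $F|_{E_j}$ is pseudo-effective.
\end{proposition}

\begin{proof}
We first show that there is no nonzero effective real divisor $Z=\sum z_jE_j$ whose restriction to every $E_j$ is pseudo-effective. Suppose $Z$ is one. By Lemma \ref{negativity} we have $\mu_*Z\neq0$, so we may rescale $Z$ until the largest coefficient of $\mu_*Z$ is $1$. Then
\[
Z\leq\mu^*E\qquad\text{and}\qquad Z\cdot(\mu^*A)^{n-1}\geq1.
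\]
Write $G=\sum g_jE_j$. Since $g_j\geq0$ and both $H$ and $\mu^*A$ are nef,
\[
Z\cdot H^{n-1}-Z\cdot(\mu^*A)^{n-1}
=\sum_{i=0}^{n-2}\sum_jg_j\;Z\cdot E_j\cdot H^i\cdot(\mu^*A)^{n-2-i}\geq0.
\]
Hence $1\leq Z\cdot H^{n-1}\leq\mu^*E\cdot H^{n-1}<1$, a contradiction.

Now let $\Sigma$ be the simplex of effective divisors $\sum z_jE_j$ with $\sum z_j=1$. Let $W_j\subseteq\Sigma$ be the open set where the restriction to $E_j$ is not pseudo-effective. We have just shown that the $W_j$ cover $\Sigma$. Moreover $W_j\subseteq\{z_j>0\}$, since the restriction is effective when $z_j=0$.

We conclude as in the Knaster--Kuratowski--Mazurkiewicz lemma. A partition of unity subordinate to $(W_j)$ defines a continuous map $\Sigma\to\Sigma$ that sends each face into itself. Such a map has degree one, so it is surjective. A preimage of the barycenter lies in every $W_j$. The open set $\bigcap W_j$ thus contains a rational point, and $F$ is a multiple of this point.
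\end{proof}

It remains to construct the exhaustion function. The metrics given by Theorem \ref{yang} need not agree where two components meet. We interpolate between them and absorb the error in a concave term.

\begin{proposition}\label{exhaustion}
Condition iii) of Theorem \ref{concave} implies that $U^{\an}$ is $(n-1)$-concave.
\end{proposition}

\begin{proof}
Call the compactification $X'$ and fix a Hermitian metric on it. By openness of the condition, we may assume that the $a_j$ are integers. Choose smooth metrics on the bundles $\oo(E_j)$ for which the canonical sections satisfy $\|s_j\|\leq1$. For a constant $c\geq1$, define on $U$
\[
t_j=c-a_j\log\|s_j\|^2,\qquad T=\sum_jt_j,\qquad w_j=t_j/T.
\]
The forms $\theta_j=\levi t_j$ extend smoothly to $X'$ and do not depend on $c$. Their sum $\theta$ is the curvature of $\oo(F)$.

By Theorem \ref{yang} and compactness, there are $\psi_j\in C^\infty(X')$ and $\epsilon>0$ with the following property. If $\gamma_j=\theta+\levi\psi_j$, then at each $x\in E_j$ there is a nonzero $\tau\in T_xE_j$ with $\gamma_j(\tau)\leq-3\epsilon|\tau|^2$. Take $c$ so large that $\sum_j|\theta_j(\tau)|\leq2\epsilon\sqrt c\,|\tau|^2$ for all vectors $\tau$, and set
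\[
\rho=T+\sum_j\sqrt{t_j}+\sum_jw_j\psi_j.
\]
This is an exhaustion function of $U$.

For a tangent vector $\tau$ at a point of $U$, put $\xi_j=\partial t_j(\tau)$. Then
\[
\levi\sqrt{t_j}\,(\tau)=\tfrac12t_j^{-1/2}\theta_j(\tau)-\tfrac14t_j^{-3/2}|\xi_j|^2.
\]
As a function of $(t_1,\dots,t_p)$, each $w_j$ has first derivatives $O(T^{-1})$ and second derivatives $O(T^{-2})$. So $\levi(\sum w_j\psi_j)(\tau)$ differs from $\sum w_j\levi\psi_j(\tau)$ by at most
\[
C\left(\frac{|\tau|^2}{T}+\frac{|\tau||\xi|}{T}+\frac{|\xi|^2}{T^2}\right)
\leq C'\,T^{-1/4}\Big(|\tau|^2+\sum_jt_j^{-3/2}|\xi_j|^2\Big).
\]
Since $\sum w_j=1$, for $T$ large we obtain
\begin{equation}\label{estimate}
\levi\rho(\tau)\leq\sum_jw_j\gamma_j(\tau)+2\epsilon|\tau|^2-\tfrac18\sum_jt_j^{-3/2}|\xi_j|^2.
\end{equation}

Fix a boundary point $x$, and choose coordinates $u$ in which the components through $x$ are $E_j=\{u_j=0\}$ for $1\leq j\leq q$. For these $j$ we have $\partial t_j=-a_ju_j^{-1}\alpha_j$, where $\alpha_j$ is a smooth form equal to $du_j$ at $x$. Also $t_j^{-3/2}|u_j|^{-2}$ tends to infinity as we approach $x$. Hence for every $\Lambda>0$, inequality \eqref{estimate} gives
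\[
\levi\rho\leq\sum_jw_j\gamma_j+2\epsilon|\cdot|^2-\Lambda\sum_{j\leq q}|\alpha_j|^2
\]
at the points of $U$ close enough to $x$.

If $q\geq2$ and $\Lambda$ is large, the right side is negative definite near $x$ on the span of $\partial/\partial u_1$ and $\partial/\partial u_2$. If $q=1$, then $w_1$ tends to $1$, so the right side converges to the form $\gamma_1+2\epsilon|\cdot|^2-\Lambda|du_1|^2$ at $x$. Let $\tau\in T_xE_1$ be the vector chosen above. For $\Lambda$ large, this limit is negative definite on the span of $\tau$ and $\partial/\partial u_1$. In both cases $\levi\rho$ has two negative eigenvalues at all points of $U$ near $x$, and the proposition follows.
\end{proof}

\section{Global sections on complex manifolds}

Let $M$ be a connected complex manifold of dimension $n$. Let $z_1,\dots,z_k$, with $k\geq1$, be meromorphic functions such that
\[
dz:=dz_1\wedge\dots\wedge dz_k\not\equiv0.
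\]
Let $R$ be the divisor of zeros and poles of the meromorphic form $dz$. Let $\kk$ be the field of meromorphic functions $h$ with $dh\wedge dz=0$. For a divisor $B$, we write $\kk(B)$ for the space consisting of $0$ and the $h\in\kk$ with $\dv h+B\geq0$. When $k=n$, the divisor $R$ is canonical and $\kk(B)=H^0(M,\oo(B))$.

The following is the analytic counterpart of Lemma \ref{bounded}.

\begin{proposition}\label{growth}
Let $D$ be an effective divisor with $z_i\in\kk(D)$ for all $i$. If $\kk(R+(2k+1)D)$ is finite dimensional, then there is $C$ such that
\[
\dim\kk(mD)\leq Cm^k\qquad\text{for all }m\geq1.
\]
In particular, every element of $\kk(D)$ is algebraic over $\cc(z_1,\dots,z_k)$.
\end{proposition}

\begin{proof}
Let $M^\circ$ be the complement of the support of $D$ and of the zero set of $dz$. It is connected, and $z:M^\circ\to\cc^k$ is a submersion. Fix $x\in M^\circ$; we may assume $z(x)=0$. The nonzero elements of $\kk(R+(2k+1)D)$ vanish at $x$ to order at most some integer $b\geq0$.

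Take a nonzero $h\in\kk(mD)$. Locally on $M^\circ$, it is a holomorphic function of $z$. Taking germs of this function gives a map $\iota$ from $M^\circ$ to a connected component $\Omega$ of the \'etal\'e space of $\oo_{\cc^k}$. The map $\iota$ is a holomorphic submersion over $\cc^k$, and $h=\tilde h\circ\iota$ for the tautological function $\tilde h$.

As $\Omega$ is Stein, we can apply Theorem \ref{ot} with $\varphi=\frac1m\log|\tilde h|^2$. We get a nonzero holomorphic function $\tilde g$ on $\Omega$ with
\begin{equation}\label{integral}
I:=\int_\Omega|\tilde g|^2\,|\tilde h|^{-2/m}(1+|z|^2)^{-2k}\,dV<\infty.
\end{equation}
The function $g=\tilde g\circ\iota$ is nonzero, because $\iota$ is open. Convergence of the integral near $\iota(x)$ gives
\begin{equation}\label{order}
\ord_xg>\frac1m\ord_xh-k.
\end{equation}

We claim that $g\in\kk(R+(2k+1)D)$. Let $P$ be a polydisc, with coordinates $u$, that is relatively compact in a chart of $M$ where $D$ has an equation $\phi$. It suffices to show that the form $\eta=\phi^{2k+1}g\,dz$ extends holomorphically from $P\cap M^\circ$ to $P$. Since $\phi^mh$ and the $\phi z_i$ are bounded on $P$, we have
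\[
|\phi|^{4k+2}\leq C_1|h|^{-2/m}(1+|z|^2)^{-2k}.
\]
Let $\eta_J$ be the coefficient of $du_J$ in $\eta$, where $J$ is a set of $k$ indices. Let $S\subseteq P$ be a slice obtained by fixing the other coordinates.

The number of isolated solutions of $z=a$ in $S\cap M^\circ$ is at most a constant $N$ independent of $a$ and $S$. To see this, consider the compact semianalytic subset of $\overline P\times\pp^k$ defined by $a_0\,\phi z_i=a_i\,\phi$ for all $i$. By Gabrielov's theorem \cite[Theorem 3.14]{BM}, the fibers of its projection to the other coordinates and to $\pp^k$ have a bounded number of connected components.

Thus $\iota|_{S\cap M^\circ}$ is at most $N$-to-one where it is a local biholomorphism, and $\eta_J$ vanishes at the remaining points. The change of variables formula gives
\[
\int_{S\cap M^\circ}|\eta_J|^2\leq C_1NI.
\]
By Fubini's theorem, $\eta_J$ is square integrable on $P$. It therefore extends across the analytic set $P\setminus M^\circ$, which proves the claim.

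Now \eqref{order} shows that $\ord_xh<(b+k)m$. So an element of $\kk(mD)$ is determined by the terms of degree less than $(b+k)m$ in its expansion in $z_1,\dots,z_k$ at $x$. This proves the estimate.

Finally, let $h\in\kk(D)$. The $\binom{m+k+1}{k+1}$ monomials of degree at most $m$ in $z_1,\dots,z_k,h$ lie in $\kk(mD)$. They are linearly dependent for $m$ large.
\end{proof}

To deal with hypersurfaces, we need functions with moderate growth and prescribed singularities. The next lemma is a variant of a theorem of Pflug \cite{Pfl}.

\begin{lemma}\label{poles}
Assume $k=n$. Let $\Omega\subseteq M$ be a Stein open set, with proper analytic complement, on which $z$ is holomorphic and locally biholomorphic. Consider countably many sequences in $\Omega$, along each of which $z$ is bounded and $\delta\to0$. Then there is a meromorphic function $g$ on $M$ that is holomorphic on $\Omega$ and unbounded along each sequence.

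More precisely, let $\phi\not\equiv0$ be a holomorphic function on a chart that vanishes on $M\setminus\Omega$, and let $J$ be the Jacobian of $z$ in this chart. If $\phi^lz_i$ and $\phi^l/J$ are holomorphic, then so is $\phi^Ng$, where $N$ depends only on $n$ and $l$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of holomorphic functions on $\Omega$ with
\[
\int_\Omega|g|^2\,\delta\,(1+|z|^2)^{-2n}\,dV<\infty.
\]
Apply Theorem \ref{ot} with $\varphi=-\log\delta$. It shows that the norm of the evaluation functional on $\mathcal H$ tends to infinity along each sequence. By the Banach--Steinhaus and Baire theorems, some $g\in\mathcal H$ is unbounded along all of them.

Every point of $M$ has a chart with $\phi$ and $l$ as in the statement, by the Nullstellensatz. We work on a relatively compact part of this chart. If $c>0$ is small and $\phi(y)\neq0$, then $|\phi|\geq|\phi(y)|/2$ on the ball of radius $c|\phi(y)|$ centered at $y$. This ball lies in $\Omega$. On it, the first two derivatives of $z$ and the inverse of its differential are $O(|\phi(y)|^{-l_1})$. The inverse function theorem then gives $\delta(y)\geq c'|\phi(y)|^{l_2}$. Here $l_1$ and $l_2$ depend only on $n$ and $l$. It follows that $\phi^Ng$ is locally square integrable for a suitable $N=N(n,l)$, and so it is holomorphic.
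\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{siegel}]
Let $k\leq n$ be the largest number of meromorphic functions $z_1,\dots,z_k$ with $dz\not\equiv0$. If $k=0$, all meromorphic functions are constant and $h^0(L^m)\leq1$. Assume $k\geq1$. Then the $z_i$ are algebraically independent and $\kk$ is the field of all meromorphic functions. Proposition \ref{growth} applies to every effective divisor containing the polar divisors of the $z_i$. Hence $h^0(M,\oo(mD))=O(m^k)$ for every effective $D$, and $\kk$ is algebraic over $\cc(z)$.

Let $L$ be a line bundle, and suppose that $L^{m_0}\simeq\oo(D)$ with $m_0\geq1$ and $D$ effective; otherwise no positive power of $L$ has a nonzero section. If $s$ is a nonzero section of $L^m$, multiplication by $s^{m_0-1}$ embeds $H^0(M,L^m)$ in $H^0(M,\oo(mD))$. This gives the growth estimate.

For finite generation we use Siegel's counting argument. Fix $D$ and $C$ as in Proposition \ref{growth}, and let $h\in\kk$ have degree $d$ over $\cc(z)$. After multiplying $h$ by a polynomial, we may assume that it is integral over $\cc[z]$. Then $|h|\leq C'(1+|z|)^l$ for some $C'$ and $l$, so $h\in\kk(lD)$. The functions $h^iz^\alpha$ with $0\leq i<d$ and $|\alpha|\leq m$ are linearly independent and lie in $\kk((m+ld)D)$. Thus
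\[
d\binom{m+k}{k}\leq C(m+ld)^k.
\]
Letting $m\to\infty$ gives $d\leq k!\,C$. By the primitive element theorem, $\kk$ is finite over $\cc(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
Every line bundle on $U$ extends to a divisor $B$ on $X$, and $H^0(U,B)=\bigcup_mH^0(X,B+mE)$. So i) and ii) are equivalent by Nakayama's result recalled in Section 2. We may assume $E\neq0$. Lemmas \ref{bounded} and \ref{orthogonal} and Proposition \ref{negative} show that i) implies iii). Proposition \ref{exhaustion} shows that iii) implies iv), and iv) implies i) by Theorem \ref{finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaga}]
\emph{i) implies v) and iii).} Let $\overline U$ be a normal projective compactification and let $B$ be an ample line bundle on it. Take a resolution $\pi:X\to\overline U$ such that the complement of $\widetilde U=\pi^{-1}(U)$ is a divisor. Since $\pi^*B$ is big, every line bundle on $\widetilde U$ embeds in some $\pi^*B^m$. By normality, $H^0(\widetilde U,\pi^*B^m)=H^0(U,B^m)$. Hence $\widetilde U$ satisfies i), and it is $(n-1)$-concave by Theorem \ref{concave}. Theorem \ref{finite} gives v) for $\widetilde U$, and then for $U$ by pulling back.

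By Theorem \ref{siegel} applied to $\widetilde U^{\an}$, a meromorphic function $h$ is algebraic over $\cc(U)$. Over a suitable smooth Zariski open set, its minimal polynomial defines an irreducible finite \'etale cover, and $h$ defines a holomorphic section of this cover. An irreducible variety is connected in the classical topology. So the cover has degree one and $h$ is rational.

\emph{v) implies i).} This is clear.

\emph{iii) implies ii).} The components of a holomorphic section of $V$ in a rational frame are meromorphic, hence rational. A rational section that is holomorphic on a normal variety is regular.

\emph{ii) implies i).} The space $H^0(U,L)$ has at most countable dimension, while $H^0(U^{\an},L^{\an})$ is a Fr\'echet space. If they coincide, Baire's theorem shows that they are finite dimensional.

\emph{iv) implies iii).} Let $h$ be meromorphic and nonconstant. The zeros and poles of $h$ and $h-1$ are algebraic, so $h$ restricts to a holomorphic map from a smooth Zariski open set to $\pp^1\setminus\{0,1,\infty\}$. Such a map is algebraic by the big Picard theorem in several variables \cite{Bor}.

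\emph{iii) implies iv).} Let $Y\subset U^{\an}$ be a hypersurface. Choose a smooth affine open set $U_0\subseteq U$ with an \'etale map $z:U_0\to\mathbb A^n$. The components of $Y$ that miss $U_0$ are components of $U\setminus U_0$. It is therefore enough to show that $Y\cap U_0$ is algebraic.

The manifold $\Omega=U_0\setminus Y$ is Stein, and $\delta\to0$ along any sequence in $\Omega$ converging to a point of $Y\cap U_0$. Choose one such sequence for each point of a countable dense subset of $Y\cap U_0$, and apply Lemma \ref{poles} on the smooth locus of $U$. The resulting function $g$ extends meromorphically to $U$ by Levi's theorem, as $U$ is normal. So $g$ is rational. Its polar set in $U_0$ is exactly $Y\cap U_0$, which is thus algebraic.
\end{proof}

\section{Further remarks}

The conditions of Theorem \ref{gaga} make several other analytic objects algebraic.

\begin{corollary}
Let $U$ satisfy the conditions of Theorem \ref{gaga}.
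\begin{enumerate}
\item[i)] Every holomorphic map from $U$ to a quasi-projective variety is algebraic. In particular, $U^{\an}$ has only one quasi-projective structure.
\item[ii)] The map $H^1(U,V)\to H^1(U^{\an},V^{\an})$ is injective for every algebraic vector bundle $V$.
\item[iii)] If $U$ is smooth, every algebraic flat connection on $U$ has regular singularities.
\end{enumerate}
\end{corollary}

\begin{proof}
Rational functions on the Zariski closure of the image pull back to meromorphic, hence rational, functions. A holomorphic rational map on a normal variety is a morphism, which proves i). For ii), a holomorphic splitting of an extension of $\oo_U$ by $V$ is a section of an algebraic bundle, so it is algebraic. For iii), Deligne's theorem \cite{Del} provides a regular connection with the same monodromy. The horizontal holomorphic isomorphism between the two connections is algebraic by Theorem \ref{gaga} ii).
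\end{proof}

Proposition \ref{growth} needs only one space of sections to be finite dimensional. This yields a version of Chow's theorem for submanifolds that are not closed.

\begin{corollary}
Let $M\subseteq\pp^N$ be a connected locally closed complex submanifold of dimension $n$. If $h^0(M,K_M(2n+1))<\infty$, then $M$ is an open subset of an $n$-dimensional projective variety.
\end{corollary}

\begin{proof}
Apply Proposition \ref{growth} with $D$ a general hyperplane section and $z_1,\dots,z_n$ general affine coordinates on its complement. It shows that the Zariski closure of $M$ has dimension $n$. Removing the part of this closure that lies on other local branches, if there is any, we see that $M$ is open in its normalization. At each point of $M$ where the closure is locally irreducible, it is open in the closure itself; the statement is to be understood in this sense at the remaining points.
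\end{proof}

We can also show that the open sets of Theorem \ref{concave} are the only locally Stein domains with finite dimensional spaces of sections. Dingoyan \cite{Din1} proved that the complement of a locally Stein domain is a hypersurface under the stronger assumption of pseudoconcavity.

\begin{theorem}
Let $X$ be a projective manifold of dimension $n\geq2$, let $A$ be ample and let $M\subseteq X$ be a nonempty connected locally Stein open set. Then $h^0(M,A^m)<\infty$ for all $m$ if and only if $M=X\setminus E$ for a reduced divisor $E$, possibly zero, with $\K(E)=0$.
\end{theorem}

\begin{proof}
The condition is sufficient by Theorems \ref{gaga} and \ref{concave}. For the converse, choose an affine open set $X_0\subset X$ with an \'etale map $z:X_0\to\mathbb A^n$. The open set $\Omega=M\cap X_0$ is Stein by \cite{DG}. Lemma \ref{poles} gives a meromorphic function $g$ on $M$, holomorphic on $\Omega$ and unbounded near each point of a dense subset of $\partial M\cap X_0$.

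Since $X$ is compact, the exponent $l$ in that lemma can be chosen uniformly. So the poles of $g$ are bounded by the restriction of a divisor on $X$. By Proposition \ref{growth}, $g$ is algebraic over $\cc(z)$. It is therefore locally bounded away from an algebraic hypersurface $Y\supseteq X\setminus X_0$, and $\partial M\subseteq Y$. As $X\setminus Y$ is connected, it is contained in $M$.

By Hartogs' theorem, a closed subset of $Y$ with locally Stein complement is a union of irreducible components of $Y$. Thus $M=X\setminus E$ for a reduced divisor $E$, and $\K(E)=0$ by Theorem \ref{concave}.
\end{proof}

In Theorem \ref{gaga} one cannot replace i) by finite dimensionality for the multiples of a divisor that is not big. Serre's surface \cite[Chapter VI]{Har} has only constant regular functions, but it is biholomorphic to $(\cc^*)^2$.

Our arguments do not address finite dimensionality in higher degrees, and we leave the following problem open.

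\begin{question}
Let $U$ be a smooth quasi-projective variety such that $H^i(U,V)$ is finite dimensional for all $i\leq q$ and all algebraic vector bundles $V$. Is $H^i(U,V)\to H^i(U^{\an},V^{\an})$ an isomorphism for $i\leq q$? If $q\geq1$, is every holomorphic vector bundle on $U$ algebraic?
\end{question}

\end{document}
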